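\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\E}{\mathbf E}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\title{On the fluctuation of Chern numbers for random matrices}
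\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20, 60F05, 81Q70}
\keywords{Chern number, Berry curvature, parametric GUE, central limit theorem}

\begin{document}

\begin{abstract}
The Chern numbers of a Hamiltonian depending on two parameters are the integers of the quantum Hall effect. Since the work of Walker and Wilkinson in 1995, their fluctuations in chaotic systems have been predicted to be universal, on the basis of scaling arguments and simulations for the parametric GUE. We prove this prediction for the parametric GUE over an arbitrary closed oriented surface. The bulk Chern numbers are asymptotically jointly Gaussian, and their covariance is the number of correlation cells times a universal sequence. This sequence is not summable, which confirms the numerical finding that different gaps are correlated over long ranges. The proof carries the Wick theorem of Cipolloni, Erd\H{o}s and Schr\"oder for parametric ensembles down to the scale of individual eigenvalues.
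\end{abstract}

\maketitle

\section{Introduction}

When a chaotic quantum system depends on external parameters, its eigenvectors lose their memory after a very small change of the parameters. A single sample therefore contains many nearly independent spectra. Topological invariants are integrals over the whole parameter space, so they add up the contributions of all these spectra. They are insensitive to small perturbations, but from sample to sample they should fluctuate like sums of independent random variables.

\subsection{Chern numbers and predictions from physics}

Let $H(x)$ be an $N\times N$ Hermitian matrix depending smoothly on a point $x$ of a closed oriented surface $\Sigma$. Generically its eigenvalues never meet, and the projection $\Pi_j(x)$ onto the lowest $j$ eigenvectors defines a vector bundle over $\Sigma$. Its Chern number
\begin{equation}\label{chern}
\cC_j:=\frac{\ii}{2\pi}\int_\Sigma \Tr\bigl(\Pi_j\dif\Pi_j\wedge\mathrm d\Pi_j\bigr)\in\Z
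\end{equation}
is called the $j$-th \emph{gap Chern number}, and $\cC_j-\cC_{j-1}$ is the Chern number of the $j$-th \emph{band}. If $\Sigma$ is a Brillouin zone, then $\cC_j$ is the quantised Hall conductance of $j$ filled bands~\cite{TKNN}.

Walker and Wilkinson~\cite{WW} proposed that these integers have universal statistics in complex systems. The reference model is a Gaussian field of GUE matrices. Gat and Wilkinson~\cite{GW} made the picture quantitative by means of a scaling hypothesis for the correlations of the Berry curvature, the integrand in~\eqref{chern}. Swartzberg, Wilkinson and Gat~\cite{SWG} tested it numerically. The prediction is that the Chern numbers are approximately Gaussian, with
\begin{equation}\label{prediction}
\text{variance}\approx\text{universal constant}\times\text{area}\times(\text{density of states})^2\times\text{mean square level velocity},
\end{equation}
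as soon as the right hand side is large. It was originally conjectured that the Chern numbers of different gaps are uncorrelated. The simulations in~\cite{SWG} show instead a weak and slowly decaying correlation.

\subsection{Our results}

We consider $H(x)=\sum_\alpha s_\alpha(x)H_\alpha$, where the $H_\alpha$ are independent GUE matrices and $s$ embeds $\Sigma$ into a unit sphere. The simplest example is $s_1H_1+s_2H_2+s_3H_3$ with $s\in S^2$. We reach two conclusions as $N\to\infty$.
\begin{enumerate}[label=(\alph*)]
\item Any fixed number of consecutive bulk Chern numbers are asymptotically jointly Gaussian, and~\eqref{prediction} holds. The constant is finite and positive, and it is the same for all surfaces, all correlation functions of the field and all energies. The only exception is forced by a symmetry at the centre of the spectrum, see Remark~\ref{rem:centre}.
\item In the limit, the sum of $\ell$ consecutive normalised gap Chern numbers has variance of order $\ell\log\ell$. Hence the conjecture that different gaps are uncorrelated is false.
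\end{enumerate}

\subsection{Relations to previous mathematical results}

To our knowledge, even the order of magnitude in~\eqref{prediction} had not been proved. More is known about the one dimensional analogue, the winding number of a chiral random matrix field~\cite{HKGG,THGGK}. That invariant is the winding of a determinant, and it is analysed through averages of ratios of determinants. The curvature in~\eqref{chern} depends on eigenvectors. Two existing methods for parametric ensembles come close to our problem.

\subsubsection{Limitations of the resolvent central limit theorem}
Our starting point is the work of Cipolloni, Erd\H{o}s and Schr\"oder~\cite{SFF} on the spectral form factor. They prove a Wick theorem for the resolvents $G^s$ of $H^s=\sum_\alpha s_\alpha H_\alpha$ at different parameters, and use it to show that averaging in $s$ reduces fluctuations. Their idea is to integrate by parts in the common matrices $H_\alpha$ and to control the resulting mixed products by the two-resolvent law
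\begin{equation}\label{twoG}
\frac1N\Tr G^s(z)G^r(w)\approx\frac{m(z)m(w)}{1-\langle s,r\rangle m(z)m(w)},
\end{equation}
where $m$ is the Stieltjes transform of the semicircle law. We follow this scheme. However, the results of~\cite{SFF} concern linear statistics well above the level spacing. The variance of $\cC_j$ comes from the few eigenvalues next to a gap with a fixed label. Moreover, small gaps make the variance of the curvature infinite.

\subsubsection{Limitations of the known independence results}
On the microscopic scale, the same authors showed by Dyson Brownian motion that the gaps of two matrices of a parametric family are asymptotically independent~\cite{Quenched}. Such a statement gives a law of large numbers. Here $\Sigma$ contains order $N$ correlation cells, so a central limit theorem requires correlations of distant cells to be $o(1/N)$, with corresponding bounds for all higher moments.

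\subsection{Summary}
The missing precision comes from the algebraic form of the curvature, which is bilinear in the two derivatives of $H(x)$. Integrating both of them by parts, and using an upper bound of the size~\eqref{twoG} on the microscopic scale, we show that every isolated point in a correlation function costs the inverse square of its distance to the others. Only close pairs survive, and these factorise. The singularity of the curvature is removed by an exact covariance formula and a Hardy inequality.

Some of the tools are known. Eigenvector overlap bounds like Lemma~\ref{lem:overlap}(i) appear in~\cite{Benigni,Quenched,CEHK}, and our short proof uses the residue formula from~\cite{ESY}. The quadratic form~\eqref{energy} is a relative of the Dirichlet form of the eigenvector moment flow~\cite{BY}. Estimating a variance by duality with a Dirichlet form is familiar from~\cite{KV}.

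\subsection*{Notations and conventions}
We write $f\lesssim g$ if $f\le Cg$ with $C$ independent of $N$, and $f\sim g$ if $f\lesssim g\lesssim f$. We write $X\prec Y$ or $X=O_\prec(Y)$ if, for all $\epsilon,D>0$ and large $N$, the probability of $|X|>N^\epsilon Y$ is at most $N^{-D}$. Such bounds are uniform in labels, points of $\Sigma$ and correlation coefficients. They pass to expectations and conditional expectations when $\E|X|^2\le N^C$ and $Y\ge N^{-C}$ is deterministic, and we use this without comment.

\section{Statement of the main results}

GUE matrices are normalised by $\E|h_{ab}|^2=1/N$, so that the limiting density of states is $\rho_{\rm sc}(E)=\frac1{2\pi}\sqrt{(4-E^2)_+}$.

\begin{definition}\label{def:field}
Let $\Sigma$ be a smooth closed oriented surface. Let $s$ be a smooth injective immersion of $\Sigma$ into the unit sphere of $\R^k$ or of $\ell^2$. Neither depends on $N$. The \emph{parametric GUE} is the smooth Gaussian field
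\[
H(x):=\sum_\alpha s_\alpha(x)H_\alpha,\qquad x\in\Sigma,
\]
where the $H_\alpha$ are independent GUE matrices. We give $\Sigma$ the metric induced by $s$ and denote its area by $|\Sigma|$.
\end{definition}

The correlation coefficient of $H(x)$ and $H(y)$ is $c(x,y):=\langle s(x),s(y)\rangle$. By compactness $|s(x)-s(y)|$ is comparable with the distance of $x$ and $y$. Hence
\begin{equation}\label{area}
\text{the area of }\{y:|s(y)-v|\le\delta\}\text{ is }O(\delta^2),\quad\text{uniformly in }v.
\end{equation}
Matrices with a multiple eigenvalue have codimension three. Almost surely the field avoids them, and the numbers~\eqref{chern} are well defined. Their laws are symmetric, since $H\mapsto\overline H$ changes their signs.

\subsection{Central limit theorem for Chern numbers}
Fix $E\in(-2,2)$ and labels $j=j(N)$ with $j/N\to\int_{-2}^E\rho_{\rm sc}$. We assume throughout that
\begin{equation}\label{ass}
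E\ne0\quad\text{or}\quad s(\Sigma)\text{ contains no antipodal pair}.
\end{equation}
Set $\rho:=\rho_{\rm sc}(E)$ and $\nu:=N\rho^2$. The density of states is $N\rho$ and the mean square level velocity is $1/N$. Thus the product in~\eqref{prediction} is a constant times $\nu|\Sigma|$.

\begin{theorem}[Universal Gaussian fluctuations]\label{thm:clt}
There is a function $\Gamma\colon\Z\to\R$, independent of $\Sigma$, $s$, $E$ and $j$, with the following property. As $N\to\infty$, the sequence
\[
\Bigl(\frac{\cC_{j+n}}{\sqrt{\nu|\Sigma|}}\Bigr)_{n\in\Z}
\]
converges in finite dimensional distributions to the centred Gaussian sequence with covariance $\Gamma(n-n')$. The covariances converge as well.
\end{theorem}

\subsection{Correlations between different gaps}

\begin{theorem}[The limiting covariance]\label{thm:cov}
For all finitely supported real sequences $(\alpha_n)$ and all $\ell\ge2$ we have, with absolute constants,
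\[
\sum_{n,n'}\alpha_n\alpha_{n'}\Gamma(n-n')\gtrsim\sum_n\alpha_n^2,\qquad
\sum_{n,n'=1}^{\ell}\Gamma(n-n')\sim\ell\log\ell .
\]
In particular, the limit in Theorem~\ref{thm:clt} is nondegenerate and $\sum_n|\Gamma(n)|=\infty$.
\end{theorem}

\begin{corollary}
The band Chern number $\cC_j-\cC_{j-1}$ is asymptotically normal with variance $(\gamma+o(1))\nu|\Sigma|$, where $\gamma=2\Gamma(0)-2\Gamma(1)>0$ is universal.
\end{corollary}

\begin{remark}\label{rem:centre}
Assumption~\eqref{ass} cannot be dropped. For $\Sigma=S^2$ and $s(x)=x$, the identity $H(-x)=-H(x)$ gives $\cC_j=\cC_{N-j}$. This rules out a nondegenerate joint limit at $j=\lfloor N/2\rfloor$.
\end{remark}

\begin{remark}
We treat Gaussian fields, as do~\cite{GW,SWG}. The proof uses unitary invariance and does not cover general Wigner matrices $H_\alpha$. It expresses $\Gamma$ as a limit of functionals of the sine process, but not in closed form.
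\end{remark}

\subsection*{Outline}
In Section~\ref{sec:red} we state three propositions and deduce the theorems from them. Section~\ref{sec:clt} contains the two-resolvent bounds and the Wick theorem. The variance is analysed in Section~\ref{sec:var}.

\section{Reduction to local kernels}\label{sec:red}

From now on we subtract $j$ from all labels. The eigenvalues of a Hermitian matrix are thus $\lambda_{1-j}\le\dots\le\lambda_{N-j}$, with unit eigenvectors $u_a$ and projections $P_a=u_au_a^*$. We put
\[
\xi_a:=N\rho\lambda_a,\qquad g_a:=\xi_{a+1}-\xi_a .
\]
We quote two facts about the GUE.
\begin{itemize}
\item \emph{Rigidity}~\cite{EYY}. The $i$-th smallest eigenvalue differs from the $i/N$-quantile of $\rho_{\rm sc}$ by $O_\prec(N^{-2/3}\min(i,N+1-i)^{-1/3})$.
\item \emph{Convergence at a fixed label.} For fixed $M$, the vector $(\xi_a-\xi_0)_{|a|\le M}$ converges in law to the corresponding points of the unit density sine process under its Palm measure. This follows from the sine kernel limit and the independence of the label proved in~\cite[Theorem 2.2]{EY}; for one gap see also~\cite{Tao}. The limiting gaps are positive and have mean one. We write $\E_{\sin}$ for the limiting expectation.
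\end{itemize}

A \emph{kernel} is a real antisymmetric array $K=(K_{ab})$ of measurable functions of the eigenvalues, bounded wherever the gaps are bounded away from zero. It defines a real two-form on the space of Hermitian matrices,
\begin{equation}\label{omega}
\omega_K(H)[V,V']:=\ii N\sum_{a,b}K_{ab}\Tr(P_aVP_bV').
\end{equation}
Let $\partial_1,\partial_2$ be a positive orthonormal frame at $x$, and set
\[
Y_K(x):=\omega_K(H(x))[\partial_1H(x),\partial_2H(x)],\qquad
F_K:=\sqrt{\frac{\nu}{|\Sigma|}}\int_\Sigma Y_K(x)\dif x .
\]
The choice of the frame does not matter. Since $s,\partial_1s,\partial_2s$ are orthonormal, $H(x),\partial_1H(x),\partial_2H(x)$ are independent GUE matrices. First order perturbation theory in~\eqref{chern} gives
\begin{equation}\label{Kn}
\frac{2\pi\,\cC_{j+n}}{\sqrt{\nu|\Sigma|}}=F_{K^{(n)}},\qquad
K^{(n)}_{ab}:=\frac{\one(a\le n)-\one(b\le n)}{(\xi_a-\xi_b)^2}.
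\end{equation}

\subsection{Variance bound and CLT for kernels}

\begin{proposition}\label{pro:bound}
For every kernel, with a constant depending only on $\Sigma$ and $s$,
\[
\E F_K^2\lesssim\|K\|_*^2:=\E\sum_{a<b}\frac{K_{ab}^2(\xi_b-\xi_a)^2}{b-a}.
\]
\end{proposition}

Fix $m\ge1$ and let $I:=\{a:|a|\le m+3\}$. We call $K$ \emph{local} if $K_{ab}=0$ unless $|a|,|b|\le m$, and if in that case
\[
K_{ab}=\kappa_{ab}(g_{-m-3},\dots,g_{m+2}),\qquad \kappa_{ab}\in C_c^\infty\bigl((0,\infty)^{2m+6}\bigr),
\]
with $\kappa$ independent of $N$.

\begin{proposition}\label{pro:var}
For a local kernel, $\E F_K^2$ converges to a limit $v(\kappa)$ that depends only on $\kappa$. For every finitely supported antisymmetric array $L$ of real numbers,
\begin{equation}\label{lower}
\Bigl(\E_{\sin}\sum_{a,b}K_{ab}L_{ab}\Bigr)^2\lesssim v(\kappa)\,\cE_0(L),\qquad
\cE_0(L):=\sum_{a<b}\sum_l\frac{(L_{al}-L_{bl})^2}{(b-a)^2},
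\end{equation}
with a constant independent of $\kappa$ and $L$.
\end{proposition}

\begin{proposition}\label{pro:clt}
For a local kernel, $F_K$ converges in law to a centred Gaussian with variance $v(\kappa)$.
\end{proposition}

To apply these propositions we need gap estimates without the $N^\epsilon$ loss of rigidity.

\begin{lemma}\label{lem:gap}
For the GUE, uniformly in the labels and in $\delta>0$,
\[
\E\sum_{b\ne a}(\xi_a-\xi_b)^{-2}\le\rho^{-2},\qquad
\E(\xi_b-\xi_a)^{-2}\lesssim(b-a)^{-2},\qquad
\E\,g_a^{-2}\one(g_a\le\delta)\lesssim\delta .
\]
\end{lemma}

\begin{proof}
Let $p\propto\prod_{b<l}(\lambda_l-\lambda_b)^2e^{-N\sum\lambda_b^2/2}$ be the density of the ordered eigenvalues. Put $\sigma_n:=\sum_{b\ne a}(\lambda_a-\lambda_b)^{-n}$, and consider the vector field $X_b=(\lambda_a-\lambda_b)^{-1}$ for $b\ne a$, $X_a=-\sigma_1$. Then
\[
\operatorname{div}X=2\sigma_2,\qquad \sum_b\lambda_bX_b=1-N,\qquad
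2\sum_{b<l}\frac{X_b-X_l}{\lambda_b-\lambda_l}=-\sigma_1^2-3\sigma_2 .
\]
The field $pX$ is smooth and vanishes where two eigenvalues meet, so $\int\operatorname{div}(pX)=0$. This reads $\E(\sigma_1^2+\sigma_2)=N(N-1)$ and gives the first bound. The second follows from Jensen's inequality $(\xi_b-\xi_a)^{-2}\le(b-a)^{-3}\sum_{a\le l<b}g_l^{-2}$.

The function $p/g_a^2$ is log-concave. By Pr\'ekopa's theorem, $g_a$ has density $g^2h(g)$ with $h$ log-concave. We know that $\int h\lesssim1$ and $\int g^2h=1$, so the probability measure $\mu\propto h(g)\dif g$ has second moment $\gtrsim1$. If $q=\mu[0,\delta]$, log-concavity gives $\mu(n\delta,\infty)\le(1-q)^n$, so the second moment is $\lesssim\delta^2/q^2$. Hence $q\lesssim\delta$, which is the third bound.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:clt}}
Let $K=\sum_n\alpha_nK^{(n)}$ be a finite linear combination. Choose $\chi_\delta\in C_c^\infty((0,\infty))$ with values in $[0,1]$ and equal to one on $[\delta,1/\delta]$. Define the local kernel
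\[
K^{m,\delta}_{ab}:=K_{ab}\one(|a|,|b|\le m)\prod_{l=-m-3}^{m+2}\chi_\delta(g_l),
\]
and let $\kappa^{m,\delta}$ be the corresponding functions. Only $O(d)$ pairs with $b-a=d$ have $K_{ab}\ne0$. By Lemma~\ref{lem:gap} each contributes $O(d^{-3})$ to $\|K\|_*^2$. Hence the pairs outside $[-m,m]^2$ contribute $O(1/m)$. For the remaining pairs, $(\xi_b-\xi_a)^{-2}$ is uniformly integrable by Lemma~\ref{lem:gap}, and the gaps are tight in $(0,\infty)$. Proposition~\ref{pro:bound} therefore gives
\begin{equation}\label{approx}
\lim_{m\to\infty}\limsup_{\delta\to0}\limsup_{N\to\infty}\E(F_K-F_{K^{m,\delta}})^2=0 .
\end{equation}
By Propositions~\ref{pro:var} and~\ref{pro:clt}, $\E F_K^2$ converges to
\begin{equation}\label{valpha}
v_\alpha:=\lim_{m\to\infty}\limsup_{\delta\to0}v(\kappa^{m,\delta}),
\end{equation}
and $F_K$ converges in law to a centred Gaussian with this variance. The number $v_\alpha$ depends only on $\alpha$. It is invariant under shifts of $\alpha$, because we may replace $j$ by $j+1$. The theorem follows from~\eqref{Kn}, polarisation and the Cram\'er--Wold device, with $v_\alpha=4\pi^2\sum\alpha_n\alpha_{n'}\Gamma(n-n')$. \qed

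\subsection{Proof of Theorem~\ref{thm:cov}}
Since $\Gamma$ is universal, we may fix one ensemble and one energy, so that all constants are absolute. By Jensen's inequality, and by Lemma~\ref{lem:gap} with Fatou's lemma, $\E_{\sin}(\xi_b-\xi_a)^{-2}\sim(b-a)^{-2}$. Dominated convergence in~\eqref{lower} and~\eqref{valpha} gives
\begin{equation}\label{lower2}
\Bigl(\E_{\sin}\sum_{a,b}K_{ab}L_{ab}\Bigr)^2\lesssim v_\alpha\,\cE_0(L).
\end{equation}
Take $L_{n,n+1}=-L_{n+1,n}=\alpha_n$ and all other entries zero. Then $\sum K_{ab}L_{ab}=2\sum\alpha_n^2g_n^{-2}$ and $\cE_0(L)\lesssim\sum\alpha_n^2$. This proves the first claim.

Now let $\alpha_n=\one(1\le n\le\ell)$. For $b-a=d>0$ we have $0\le K_{ab}\le\min(d,\ell)(\xi_b-\xi_a)^{-2}$, and at most $\ell+d$ such pairs contribute. Proposition~\ref{pro:bound} and Lemma~\ref{lem:gap} yield
\[
v_\alpha\lesssim\sum_{d\ge1}(\ell+d)\min(d,\ell)^2d^{-3}\lesssim\ell\log\ell .
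\]
For the lower bound take $L_{ab}=\sgn(b-a)f_af_b$ with $f_a=(1-|a|/(2\ell))_+$. All terms $K_{ab}L_{ab}$ are nonnegative, so
\[
\E_{\sin}\sum_{a,b}K_{ab}L_{ab}\gtrsim\sum_{1\le a<b\le\ell}\frac1{b-a}\gtrsim\ell\log\ell .
\]
In $\cE_0(L)$, the terms with $l\notin[a,b]$ sum to at most $4\ell\sum_{a<b}(f_a-f_b)^2/(b-a)^2\lesssim\ell$. The terms with $a\le l\le b$ vanish unless $f_l>0$ and $f_a+f_b>0$, so their sum is $\lesssim\sum_{d}\ell\min(d,\ell)d^{-2}\lesssim\ell\log\ell$. Now~\eqref{lower2} gives $v_\alpha\gtrsim\ell\log\ell$. \qed

\section{Central limit theorem for local kernels}\label{sec:clt}

In this section we prove Proposition~\ref{pro:clt}, assuming Propositions~\ref{pro:bound} and~\ref{pro:var}. Their proofs will use only Section~\ref{sec:twoG}. Constants may now depend on $\kappa$.

\subsection{Two-resolvent bounds}\label{sec:twoG}
To a Hermitian matrix we associate
\[
\cG:=\sum_aw_aP_a,\qquad w_a:=\frac1{1+|a|}.
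\]
This is a substitute for $N^{-1}|G(z)|$ at $z=\lambda_0+\ii/N$. Let $H,W$ be independent GUE matrices and let
\begin{equation}\label{pair}
H':=cH+\sqrt t\,W,\qquad t:=1-c^2,\quad c\in[-1,1].
\end{equation}
The pair $(H,H')$ is exchangeable. Primes refer to $H'$, and $O_{ab}:=|\langle u_a,u_b'\rangle|^2$.

\begin{lemma}\label{lem:overlap}
\begin{enumerate}[label=\textup{(\roman*)}]
\item For all $a$ we have $\langle u_a,\cG'u_a\rangle\prec(1+Nt)^{-1}$. Hence $\Tr\cG\cG'\prec(1+Nt)^{-1}$.
\item If $E\ne0$ and $c\le0$, then $\Tr\cG\cG'\prec N^{-1}$.
\item Let $0<\epsilon\le1/100$, $1-c\le N^{-1+2\epsilon}$ and $M=N^{1/3}$. Then $\sum_{|b|>M}O_{ab}\prec N^{2\epsilon}/M$ for $|a|\le M/2$.
\item For fixed $b$ and $R$ we have $\E\,O_{ab}^2\one(\xi'_{b+3}-\xi'_b\le R)\lesssim(1+Nt)^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in the eigenbasis of $H$, where $W$ is still an independent GUE matrix. Remove row and column $a$ from $H'$, and let $\mu_l\in[\lambda'_l,\lambda'_{l+1}]$ be the eigenvalues of the minor. The Schur complement formula reads
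\begin{equation}\label{schur}
\frac1{\langle u_a,(H'-z)^{-1}u_a\rangle}=c\lambda_a-z+\sqrt t\,W_{aa}-\frac tN\sum_l\frac{|\gamma_l|^2}{\mu_l-z},
\end{equation}
with independent standard complex Gaussians $\gamma_l$. For $t>0$, the residue at $\lambda_b'$ gives
\[
\frac1{O_{ab}}=1+\frac tN\sum_l\frac{|\gamma_l|^2}{(\mu_l-\lambda_b')^2}
\ge1+\frac{\nu t}{(\xi'_{b+n}-\xi'_b)^2}\sum_{l=b}^{b+n-1}|\gamma_l|^2 .
\]
For $n=3$ the last sum has a finite negative second moment, which proves (iv). Fix a small $\delta>0$. Taking for $n$ an arbitrarily small power of $N$ and using rigidity, we get
\begin{equation}\label{Oab}
O_{ab}\prec(1+Nt)^{-1}\qquad\text{for }|b|\le\delta N .
\end{equation}
For $|b|>\delta N$ we have $w_b\lesssim1/N$, and $\sum_bO_{ab}=1$. Since $\sum_bw_b\lesssim\log N$, (i) follows.

By rigidity and interlacing, the right hand side of~\eqref{schur} equals
\begin{equation}\label{schur2}
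c\lambda_a-z+O_\prec(t+1/N),
\end{equation}
simultaneously for all $z$ with $\operatorname{Im}z\ge1/N$. For (ii) it suffices to show $O_{ab}\prec1/N$ for $|a|,|b|\le\delta N$. If $t\ge N^{-\epsilon'}$ for an arbitrarily small $\epsilon'>0$, use~\eqref{Oab}. Otherwise take $z=\lambda_b'+\ii/N$. Then $|c\lambda_a-z|\ge|E|/2$ by rigidity, and $O_{ab}\le N^{-1}|\langle u_a,(H'-z)^{-1}u_a\rangle|\prec N^{-1}$ by~\eqref{schur2}.

Finally, \eqref{schur2} at $z=c\lambda_a+\ii\eta$ with $\eta=M/N$ gives
\[
\sum_bO_{ab}\frac{(\lambda_b'-c\lambda_a)^2}{(\lambda_b'-c\lambda_a)^2+\eta^2}
=1-\eta\operatorname{Im}\langle u_a,(H'-z)^{-1}u_a\rangle\prec\frac{1+Nt}{M}.
\]
In (iii), rigidity gives $|\lambda_b'-c\lambda_a|\gtrsim\eta$ for all $|b|>M$. This completes the proof.
\end{proof}

Let $\cG(x)$ be associated with $H(x)$. By (i), (ii) and assumption~\eqref{ass},
\begin{equation}\label{GG}
\Tr\cG(x)\cG(y)\prec r(x,y)^{-2},\qquad r(x,y):=1+\sqrt N\,|s(x)-s(y)| .
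\end{equation}

\subsection{The cost of an isolated point}
We first make $\omega_K$ a smooth function of the matrix. Let $S_a:=\sum_{b\ne a}P_b/(\xi_a-\xi_b)$ be the reduced resolvent. Take a smooth cutoff $\chi$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and put
\[
\wt K:=K\prod_{a\in I}\chi\Bigl(\frac{\Tr S_a^2}{\log N}\Bigr),\qquad Y:=Y_{\wt K}.
\]
By Lemma~\ref{lem:gap}, $\wt K\ne K$ with probability $O(1/\log N)$. Thus $\|K-\wt K\|_*\to0$, and by Proposition~\ref{pro:bound} it suffices to prove the central limit theorem for $F_{\wt K}$.

On the support of $\wt K$ we have $|\xi_a-\xi_b|^{-2}\le2\log N$ for $a\in I$ and $b\ne a$. Together with rigidity this gives $|\xi_a-\xi_b|^{-1}\prec w_b$. So on this support each of the matrices $P_a$ and $S_a^n$, for $a\in I$ and fixed $n\ge1$, has the form
\begin{equation}\label{corner}
\cG^{1/2}B\,\cG^{1/2},\qquad\|B\|\prec1 .
\end{equation}
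If a dot denotes $(N\rho)^{-1}$ times the derivative in a Hermitian direction $Z$, then
\begin{equation}\label{calculus}
\begin{gathered}
\dot\xi_a=\Tr P_aZ,\qquad\dot P_a=S_aZP_a+P_aZS_a,\\
\dot S_a=S_aZS_a-S_a^2ZP_a-P_aZS_a^2-S_a^2\Tr P_aZ .
\end{gathered}
\end{equation}
Consider the $n$-th derivative of $\omega_{\wt K}(H)[Z_1,Z_2]$ with respect to $H$, in the directions $Z_3,\dots,Z_{n+2}$. By induction it is $N^{n+1}$ times a sum of boundedly many terms
\begin{equation}\label{monomial}
f(H)\prod\Tr(A_1Z_{i_1}A_2Z_{i_2}\cdots A_hZ_{i_h}).
\end{equation}
Here each $Z_i$ occurs exactly once in the product, and each $A$ is one of the matrices $P_a$, $S_a^{n'}$ with $a\in I$. The scalar $f$ is a polynomial in derivatives of $\kappa$ and $\chi$ and in the traces $\Tr S_a^{n'}$ with $n'\ge2$. It is bounded by a power of $\log N$ and vanishes off the support of $\wt K$.

\begin{lemma}\label{lem:isolated}
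Let $p\ge2$ be fixed, let $x_1,\dots,x_p\in\Sigma$, and put $r_i:=\min_{l\ne i}r(x_i,x_l)$. Then
\[
\E\prod_{i=1}^pY(x_i)\prec\prod_{i=1}^pr_i^{-2}.
\]
\end{lemma}

\begin{proof}
The product is linear in each of the $2p$ matrices $\partial_1H(x_i),\partial_2H(x_i)$, which we call legs. Remove all legs by Gaussian integration by parts. In each resulting term, a leg is either paired with another leg, or it differentiates one factor with respect to its argument $H(x_l)$. In both cases two of the arguments $Z$ in the expressions~\eqref{monomial} are set equal to an auxiliary GUE matrix, which is then averaged. We call this a contraction. It is weighted by the correlation coefficient of the two matrices involved.

The three matrices in one factor $Y(x_i)$ are independent. So every contraction joins two different indices $i\ne l$. The weight is at most one in modulus for two legs. For a leg at $x_i$ and the matrix $H(x_l)$ its modulus is
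\[
|\langle\partial s(x_i),s(x_l)\rangle|=|\langle\partial s(x_i),s(x_l)-s(x_i)\rangle|\le N^{-1/2}r(x_i,x_l).
\]

Since $\E Z_{ab}Z_{a'b'}=N^{-1}\delta_{ab'}\delta_{ba'}$, a contraction replaces two strings $A_1ZA_2$ and $A_3ZA_4$ by $A_1A_4$ and $A_3A_2$, with a factor $1/N$. After all contractions we are left with a product of traces of matrices of the form~\eqref{corner}. Cyclically adjacent matrices belong to different indices, so each trace has at least two factors. It is therefore stochastically dominated by the product, over adjacent pairs, of
\[
\|\cG(x_i)^{1/2}\cG(x_l)^{1/2}\|_{\rm HS}=\bigl(\Tr\cG(x_i)\cG(x_l)\bigr)^{1/2}.
\]
Each contraction creates exactly two adjacent pairs. By~\eqref{GG} it contributes $N^{-1}r(x_i,x_l)^{-2}$.

Thus a contraction of two legs gives at most $(N^{-1/2}r_i^{-1})(N^{-1/2}r_l^{-1})$. A leg at $x_i$ that differentiates in $H(x_l)$ also brings its weight and one factor $N$ from the derivative, so it gives at most $N^{-1/2}r_i^{-1}$. Altogether the legs give $N^{-p}\prod_ir_i^{-2}$. The prefactors in~\eqref{omega} give $N^p$.
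\end{proof}

\subsection{Factorisation of distant pairs}

\begin{lemma}\label{lem:factor}
Fix $q\ge1$ and $0<\epsilon\le1/100$. Let $(x_i,y_i)$, $1\le i\le q$, be pairs with $|s(x_i)-s(y_i)|\le N^{-1/2+\epsilon}$. Suppose that $|s(x)\pm s(y)|\ge N^{-\epsilon}$ whenever $x$ and $y$ belong to different pairs. Then
\[
\E\prod_{i}Y(x_i)Y(y_i)=\prod_{i}\E\,Y(x_i)Y(y_i)+O_\prec(N^{-1/6+3\epsilon}).
\]
\end{lemma}

\begin{proof}
Extend $e_i^0:=s(x_i)$ to an orthonormal basis $(e_i^\mu)$ of the span of $s,\partial_1s,\partial_2s$ at $x_i$ and $y_i$. For fixed $i$ the matrices $X_i^\mu:=\sum_\alpha(e_i^\mu)_\alpha H_\alpha$ are independent GUE matrices. The product $Y(x_i)Y(y_i)$ is a smooth function $\Phi_i$ of them, and $\Phi_i\prec1$. Let $\nabla_\mu\Phi_i$ be its gradient in $X_i^\mu$ for the scalar product $\Tr AB$.

In the eigenbasis of $H(x)$, the entries of the legs at $x$ are $O_\prec(N^{-1/2})$. By~\eqref{calculus}, the gradient of $Y(x)$ with respect to one of its three arguments is a sum of boundedly many terms
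\begin{equation}\label{terms}
u_av^*,\quad vu_a^*,\quad\beta S_a^3\qquad(a\in I),\qquad\text{where}\quad\langle u_b,v\rangle\prec\Lambda w_b,\quad\beta\prec\Lambda .
\end{equation}
Here $\Lambda=N$ for the argument $H(x)$ and $\Lambda=N^{1/2}$ for a leg. Each of these terms is $\Lambda$ times a matrix of the form~\eqref{corner}. For $\mu\ne0$, the matrix $X_i^\mu$ does not enter $H(x_i)$, and it enters $H(y_i)$ with a coefficient of modulus at most $N^{-1/2+\epsilon}$. Hence $\nabla_\mu\Phi_i$ is a sum of terms~\eqref{terms} at $x_i$ and $y_i$, with
\begin{equation}\label{sizes}
\Lambda=N\quad\text{if }\mu=0,\qquad\Lambda=N^{1/2+\epsilon}\quad\text{if }\mu\ne0 .
\end{equation}
We will change the correlation coefficients $c_{il}^{\mu\mu'}$ of $X_i^\mu$ and $X_l^{\mu'}$, $i\ne l$, linearly in a parameter $\tau\in[0,1]$. This does not change the law of a single family $(X_i^\mu)_\mu$. Gaussian interpolation gives
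\begin{equation}\label{interp}
\frac{\mathrm d}{\mathrm d\tau}\E\prod_i\Phi_i=\frac1N\sum_{i<l}\sum_{\mu,\mu'}\frac{\mathrm dc_{il}^{\mu\mu'}}{\mathrm d\tau}\,
\E\Bigl[\Tr(\nabla_\mu\Phi_i\nabla_{\mu'}\Phi_l)\prod_{h\ne i,l}\Phi_h\Bigr].
\end{equation}

\emph{Step 1.} Interpolate to the ensemble in which the $X_i^\mu$ with $\mu\ne0$ are independent of each other and of all $X_l^0$, keeping $c_{il}:=c_{il}^{00}$ fixed. Along the way, the correlation of the matrices $H$ at two points of different pairs is $c_{il}+O(N^{-1/2+\epsilon})$. So $t\gtrsim N^{-2\epsilon}$ in~\eqref{pair}, and Lemma~\ref{lem:overlap}(i) gives $\Tr\cG\cG'\prec N^{-1+2\epsilon}$ for these matrices. The terms with $\mu=\mu'=0$ are absent from~\eqref{interp}. By~\eqref{sizes} the error is
\[
O_\prec\bigl(N^{-1}\cdot N^{3/2+\epsilon}\cdot N^{-1+2\epsilon}\bigr)=O_\prec(N^{-1/2+3\epsilon}).
\]

\emph{Step 2.} Write $X_i:=X_i^0$, and let $\phi_i(X_i)$ be the average of $\Phi_i$ over its other arguments. It remains to factorise $\E\prod_i\phi_i(X_i)$. The bound of Step 1 is now useless, and we need a cancellation.

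The function $\phi_i$ is unitarily invariant. Hence $\nabla\phi_i=\sum_a\phi_{i,a}P_a$, where the $\phi_{i,a}$ depend only on the eigenvalues of $X_i$. Adding multiples of the identity to the arguments of $Y$ does not change it, because $\wt K$ depends only on differences of eigenvalues and $\wt K_{aa}=0$. So $\Tr\nabla\phi_i=0$. With $M=N^{1/3}$ we claim that
\begin{equation}\label{phi}
\sum_a\phi_{i,a}=0,\qquad\sum_a|\phi_{i,a}|\prec N,\qquad\sum_{|a|>M}|\phi_{i,a}|\prec N^{1+\epsilon}M^{-1/2}.
\end{equation}
The second bound holds because the terms~\eqref{terms} have trace norm $O_\prec(N)$. For the third, let $\Pi$ be the spectral projection of $X_i$ onto the labels $|a|>M$. By Lemma~\ref{lem:overlap}(iii), $\|\Pi u\|^2\prec N^{2\epsilon}/M$ for every eigenvector $u$ of $H(x_i)$ or $H(y_i)$ with label in $[-M/2,M/2]$. A rank one term in~\eqref{terms} contributes at most $\|\Pi u_a\|\|v\|\prec N^{1+\epsilon}M^{-1/2}$. A term $\beta S_a^3$ contributes $O_\prec(N\sum_bw_b^3\|\Pi u_b\|^2)$, which is smaller. This proves~\eqref{phi}.

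Now give $X_i$ and $X_l$ the correlation $\tau c_{il}$ for $i\ne l$. Fix $i<l$ and put $\Theta:=\nabla\phi_l\prod_{h\ne i,l}\phi_h$. For an arbitrary real vector $\lambda$, not necessarily ordered, let
\[
\theta_a(\lambda):=\E\bigl[\Theta_{aa}\,\big|\,X_i=\diag(\lambda)\bigr].
\]
By unitary invariance and~\eqref{phi}, the corresponding term of~\eqref{interp} equals
\begin{equation}\label{swap}
\frac{c_{il}}N\,\E\sum_a\phi_{i,a}\bigl(\theta_a(\lambda)-\theta_0(\lambda)\bigr),
\end{equation}
where $\lambda$ is the ordered spectrum of $X_i$. By~\eqref{sizes} and Lemma~\ref{lem:overlap}(i), every eigenvector $u_a$ of $X_i$ satisfies
\begin{equation}\label{Theta}
\langle u_a,\Theta u_a\rangle\prec N^{2\epsilon}.
\end{equation}
In particular $\theta_a(\lambda)\prec N^{2\epsilon}$.

Let $\wt\lambda$ be $\lambda$ with the entries $0$ and $a$ exchanged. Invariance under permutation matrices gives $\theta_a(\lambda)=\theta_0(\wt\lambda)$. Compare the conditional laws of $(X_h)_{h\ne i}$ given $X_i=\diag(\lambda)$ and given $X_i=\diag(\wt\lambda)$. They are Gaussian with the same covariance, which is at least $1-\tau$ times that of independent GUE matrices. Their means differ by $O(|\lambda_a-\lambda_0|)$ in Hilbert--Schmidt norm. So their total variation distance is $O(|\lambda_a-\lambda_0|\sqrt{N/(1-\tau)})$. The bound~\eqref{Theta}, for the labels $0$ and $a$, controls $\Theta_{00}$ under both laws. Using rigidity we conclude that
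\[
\theta_a(\lambda)-\theta_0(\lambda)\prec\frac{N^{2\epsilon}M}{\sqrt{N(1-\tau)}},\qquad|a|\le M .
\]
By~\eqref{phi}, the term~\eqref{swap} is $O_\prec\bigl(N^{2\epsilon}M(N(1-\tau))^{-1/2}+N^{3\epsilon}M^{-1/2}\bigr)$. Integration over $\tau$ proves the lemma.
\end{proof}

\subsection{Asymptotic Wick theorem}
We have $\E F_{\wt K}=0$. For $p\ge2$,
\begin{equation}\label{moment}
\E F_{\wt K}^p=\Bigl(\frac{\nu}{|\Sigma|}\Bigr)^{p/2}\int_{\Sigma^p}\E\prod_{i=1}^pY(x_i)\dif x_1\cdots\mathrm dx_p .
\end{equation}
By~\eqref{area}, uniformly in $x$ and $R\ge1$,
\begin{equation}\label{rint}
\int_\Sigma\frac{\mathrm dy}{r(x,y)^2}\lesssim\frac{\log N}N,\qquad
\int_{r(x,y)\ge R}\frac{\mathrm dy}{r(x,y)^4}\lesssim\frac1{NR^2}.
\end{equation}
Let $\pi(i)\ne i$ be the index that minimises $r(x_i,x_{\pi(i)})$. Ties are broken by a fixed order on unordered pairs, so all cycles of $\pi$ have length two. Suppose there are $q$ cycles. Apply Lemma~\ref{lem:isolated}, and integrate first over the points outside the cycles, starting from the leaves. By~\eqref{rint}, the configurations with this $\pi$ contribute $O_\prec(N^{p/2}N^{-(p-2q)}N^{-q})=O_\prec(N^{q-p/2})$ to~\eqref{moment}. This is negligible unless $p$ is even and $\pi$ is a pairing.

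For a pairing $\pi$, let $\Omega_\pi\subset\Sigma^p$ be the set where its pairs satisfy the hypotheses of Lemma~\ref{lem:factor}. On $\Omega_\pi$ the nearest neighbour map is $\pi$. By~\eqref{area} and~\eqref{rint},
\[
N^{p/2}\int_{\Sigma^p\setminus\Omega_\pi}\prod_{\{i,l\}\in\pi}r(x_i,x_l)^{-4}\lesssim N^{-2\epsilon}.
\]
So we may restrict the integral to $\Omega_\pi$. This set has measure $O(N^{-p/2+p\epsilon})$, and Lemma~\ref{lem:factor} factorises the integrand with a total error $O_\prec(N^{-1/6+(p+3)\epsilon})$. We then remove the restriction again, using Lemma~\ref{lem:isolated} for two points. For small enough $\epsilon$ we obtain
\[
\E F_{\wt K}^p=\one(p\text{ even})\,(p-1)!!\,\bigl(\E F_{\wt K}^2\bigr)^{p/2}+o(1).
\]
Since $\E F_{\wt K}^2\to v(\kappa)$, this proves Proposition~\ref{pro:clt}. \qed

\section{Variance calculations}\label{sec:var}

In this section the Hermitian matrices carry the scalar product $N\Tr AB$. The GUE is then the standard Gaussian measure. Let $h_\alpha$ be orthonormal coordinates, let $\partial_\alpha$ be the partial derivatives, and put $\partial^*_\alpha:=h_\alpha-\partial_\alpha$.

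\subsection{An exact covariance formula}
For a bounded kernel define
\[
T_K(H):=\sum_{a,b}K_{ab}P_a\otimes P_b .
\]
Let $T_{K,n}$ be the component of degree $n$ in its Hermite expansion, and let $\mathsf a_n:=\E\Tr T_{K,n}^2\ge0$. For the pair~\eqref{pair}, Mehler's formula gives
\begin{equation}\label{A}
A(c):=\E\Tr T_K(H)T_K(H')=\E\sum_{a,b,a',b'}K_{ab}K'_{a'b'}O_{aa'}O_{bb'}=\sum_{n\ge0}\mathsf a_nc^n .
\end{equation}
Let $J(x,y)$ be the determinant of the $3\times3$ matrix of scalar products between $(s,\partial_1s,\partial_2s)$ at $x$ and the same triple at $y$. It is continuous, $|J|\le1$, and $J(x,x)=1$.

\begin{lemma}\label{lem:exact}
We have $\mathsf a_0=0$ and $\E\,Y_K(x)Y_K(y)=J(x,y)\sum_{n\ge1}\mathsf a_n\,c(x,y)^{n-1}$.
\end{lemma}

\begin{proof}
Write a two-form as $\omega[V,V']=\sum\omega_{\alpha\beta}V_\alpha V'_\beta$. Averaging over independent GUE matrices $V,V'$ in~\eqref{omega} shows that
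\[
\sum_{\alpha,\beta}(\omega_K)_{\alpha\beta}(H)(\omega_K)_{\alpha\beta}(H')=\Tr T_K(H)T_K(H').
\]
Hence the Hermite component $\omega^n$ of $\omega_K$ has squared norm $\mathsf a_n$.

The form $\omega_K$ is invariant under unitary conjugation and changes sign under complex conjugation. Both are orthogonal maps, so $\omega^n$ has the same symmetries, and so does the polynomial vector field $X_\alpha:=\sum_\beta\partial_\beta^*\omega^n_{\alpha\beta}$. If $H$ is diagonal, then $X(H)$ commutes with all diagonal unitaries, so it is real and diagonal. Complex conjugation then gives $X(H)=-X(H)$. Thus
\begin{equation}\label{coclosed}
\sum_\beta\partial_\beta^*\omega^n_{\alpha\beta}=0 .
\end{equation}
For $n=0$ this says $\omega^0=0$.

By $L^2$ approximation we may replace $\omega_K$ by a finite sum $\omega$ of its components. Put $p_i:=\langle\partial_is(x),s(y)\rangle$, $q_l:=\langle s(x),\partial_ls(y)\rangle$ and $m_{il}:=\langle\partial_is(x),\partial_ls(y)\rangle$. Integrate the four legs by parts. The term in which no two legs are paired vanishes, because $\omega_{\alpha\beta}$ is antisymmetric and $\partial_\alpha\partial_\beta$ is symmetric. The other terms give
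\[
A(c)\det(m_{il})+(m_{11}p_2q_2+m_{22}p_1q_1-m_{12}p_2q_1-m_{21}p_1q_2)\,B(c),
\]
where
\[
B(c):=\sum_{\alpha,\beta,\gamma}\E\,\partial_\gamma\omega_{\alpha\beta}(H)\,\partial_\beta\omega_{\alpha\gamma}(H')
=\sum_nc^{n-1}\sum_{\alpha,\beta,\gamma}\E\,\omega^n_{\alpha\beta}\,\partial_\gamma^*\partial_\beta\omega^n_{\alpha\gamma}.
\]
Since $\partial_\gamma^*\partial_\beta=\partial_\beta\partial_\gamma^*-\delta_{\beta\gamma}$, identity~\eqref{coclosed} gives $B(c)=-\sum_n\mathsf a_nc^{n-1}$. The coefficient of $\mathsf a_nc^{n-1}$ is therefore the expansion of the determinant $J$.
\end{proof}

By~\eqref{area}, $\iint|c(x,y)|^{n-1}\dif x\dif y\lesssim1/n$. Consequently
\begin{equation}\label{Q}
\E F_K^2\lesssim Q(K):=\nu\sum_n\frac{\mathsf a_n}{n+1}=\nu\int_0^1A(c)\dif c .
\end{equation}

\subsection{A Hardy inequality and the proof of Proposition~\ref{pro:bound}}
Let $L$ be an antisymmetric array depending smoothly on simple eigenvalues. For $a<b$, let $Z$ be one of the two unit directions $(u_au_b^*+u_bu_a^*)/\sqrt{2N}$ and $\ii(u_au_b^*-u_bu_a^*)/\sqrt{2N}$. In this direction the eigenvalues are stationary, and $P_a$, $P_b$ have derivatives $\pm Z/(\lambda_a-\lambda_b)$. So the derivative of $T_L$ is
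\[
\frac1{\lambda_a-\lambda_b}\sum_l(L_{al}-L_{bl})(Z\otimes P_l-P_l\otimes Z).
\]
Summing the squared Hilbert--Schmidt norms over all these directions, we find
\begin{equation}\label{energy}
|\nabla T_L|^2\ge\nu\,\cE(L),\qquad\cE(L):=4\sum_{a<b}\sum_l\frac{(L_{al}-L_{bl})^2}{(\xi_b-\xi_a)^2}.
\end{equation}
Equality holds if $L$ is constant. We claim that
\begin{equation}\label{hardy}
\cE(L)\ge4\sum_{a<b}\frac{(b-a)L_{ab}^2}{(\xi_b-\xi_a)^2}.
\end{equation}
Indeed, the terms with $l\in\{a,b\}$ give $8L_{ab}^2/(\xi_b-\xi_a)^2$. Each triple $a<l<b$ occurs in three terms of $\cE(L)$. Their denominators are at most $(\xi_b-\xi_a)^2$, and their differences satisfy
\[
(L_{al}-L_{bl})+(L_{ab}-L_{lb})+(L_{la}-L_{ba})=2L_{ab}.
\]
So each of the $b-a-1$ triples with endpoints $a,b$ gives at least $\frac{16}3L_{ab}^2/(\xi_b-\xi_a)^2$. This proves~\eqref{hardy}.

Let $K$ be bounded, and consider the polynomial $T:=\sum_{n\le n_0}T_{K,n}/(n+1)$. It inherits the symmetries of $T_K$: it is Hermitian, it is equivariant under unitary and complex conjugation, and it changes sign when the two tensor factors are exchanged. At a diagonal $H$, invariance under diagonal unitaries leaves only terms $E_{aa}\otimes E_{bb}$ and $E_{ab}\otimes E_{ba}$, where $E_{ab}$ are the matrix units. The coefficients of the second kind are real and Hermitian, hence symmetric. They are also antisymmetric, so they vanish. Thus $T=T_L$ for a real antisymmetric $L$.

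Put $\sigma:=\sum_{n\le n_0}\mathsf a_n/(n+1)$. Then $\E|\nabla T|^2=\sum_{n\le n_0}n\mathsf a_n/(n+1)^2\le\sigma$. By Cauchy--Schwarz, \eqref{hardy} and~\eqref{energy},
\[
\sigma=\E\Tr T_KT=2\,\E\sum_{a<b}K_{ab}L_{ab}\le\|K\|_*\bigl(\E\,\cE(L)\bigr)^{1/2}\le\|K\|_*\sqrt{\sigma/\nu}.
\]
Letting $n_0\to\infty$ gives $Q(K)\le\|K\|_*^2$. With~\eqref{Q} this proves the proposition for bounded kernels. In general, apply it to $K_{ab}\one(|K_{ab}|\le R)$ and let $R\to\infty$ at fixed $N$. Almost surely the gaps are bounded below on $\Sigma$, so Fatou's lemma applies. \qed

\subsection{The microscopic limit}
From here on $K$ is local.

\begin{lemma}\label{lem:limit}
There is a function $A_\infty$ on $[0,\infty)$, depending only on $\kappa$, such that $A(c)\to A_\infty(\sigma_\infty)$ whenever $N\to\infty$, $c\to1$ and $\nu(1-c^2)\to\sigma_\infty^2$.
\end{lemma}

\begin{proof}
In the eigenbasis of $H$ we have
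\[
X:=N\rho H'/c-\xi_0=D+\sigma\wh W,\qquad D:=\diag(d_a),\quad d_a:=\xi_a-\xi_0 .
\]
Here $\wh W:=\sqrt NW$ has entries of variance one, and $\sigma:=\sqrt{\nu t}/c\to\sigma_\infty$. Let $X_M$ be the principal submatrix on the labels with $|a|\le M$. The eigenvalues of any principal submatrix are labelled increasingly by its own set of labels. Define
\[
\Psi(X_M):=\sum_{a,b,a',b'}\kappa_{ab}(\text{gaps of }D)\,\kappa_{a'b'}(\text{gaps of }X_M)\,(P_{a'})_{aa}(P_{b'})_{bb},
\]
with the eigenprojections of $X_M$. This function is bounded and continuous, and $A(c)=\E\Psi(X)+o(1)$ by~\eqref{A}. For fixed $M$, convergence at a fixed label shows that $\E\Psi(X_M)$ has a limit depending only on $\kappa$, $M$ and $\sigma_\infty$. It therefore suffices to prove, for large $M$ and uniformly in $N$, that
\begin{equation}\label{step}
\E|\Psi(X_M)-\Psi(X_{M^2})|\lesssim M^{-1/100}.
\end{equation}
Indeed, this bound can be summed along $M,M^2,M^4,\dots$, and $X_M=X$ for $M\ge N$.

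Put $R:=M^{1/100}$ and consider only labels $|a|\le M^2$. We may assume $|d_a|\lesssim1$ for $a\in I$, since otherwise $\Psi=0$. By Lemma~\ref{lem:gap} at the labels $\pm2^n$ and monotonicity, we have $|d_a|\ge|a|/R$ for all $a$, outside an event of probability $O(R^{-2}\log M)$.

\emph{A rough bound on the eigenvalues.}
Let $E_n$ be the coordinate projection onto $2^n\le1+|a|<2^{n+1}$, and let $E_{\le n}:=E_0+\dots+E_n$. With probability $1-O(1/M)$ we have $\|E_{\le n}\wh WE_{\le n}\|\le2^{n/2}\log M$ for all $n$. For every vector $v$ this gives
\[
\sigma|\langle v,\wh Wv\rangle|\le2\sigma\log M\,\|v\|\sum_n2^{n/2}\|E_nv\|\le\tfrac12\langle v,|D|v\rangle+R^2\|v\|^2 .
\]
By the min-max principle, the eigenvalues $\mu_a$ of any principal submatrix of $X_{M^2}$ satisfy
\begin{equation}\label{rough}
|\mu_a-d_a|\le\tfrac12|d_a|+R^2 .
\end{equation}

\emph{The outer labels produce a scalar shift.}
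Write
\[
X_{M^2}=\begin{pmatrix}X_M&\sigma B\\\sigma B^*&Z\end{pmatrix}.
\]
By~\eqref{rough}, the eigenvalue of $Z$ with label $a$ has the sign of $a$ and modulus at least $|a|/(4R)$. Hence $\Tr Z^{-2}\lesssim R^2/M$, and $\theta:=\sigma^2\Tr Z^{-1}$ satisfies $|\theta|\le R^2$. For complex $|\zeta|\le3R^2$, the Schur complement of the lower block in $X_{M^2}+\theta-\zeta$ is
\[
X_M-\zeta-\Xi(\zeta),\qquad\Xi(\zeta):=\sigma^2B(Z+\theta-\zeta)^{-1}B^*-\theta .
\]
In an eigenbasis $(e_a)$ of $X_M$, the matrix $B$ still has independent standard complex Gaussian entries, independent of $X_M$ and $Z$. By the standard tail bounds for Gaussian quadratic forms, with probability $1-O(1/M)$ all entries of $\Xi(\theta)$ are $O(R^2M^{-1/2})$ and all $\|Z^{-1}B^*e_a\|^2$ are at most $R^3/M$. The resolvent identity extends the first bound to the entries of $\Xi(\zeta)$ for all $|\zeta|\le3R^2$.

Call $\zeta$ admissible if $|\zeta|\le3R^2$ and its distance from the spectrum of $X_M$ is at least $M^{-1/4}$. By~\eqref{rough}, $X_M$ has $O(R^3)$ eigenvalues in $[-6R^2,6R^2]$, and $\Tr|X_M-\zeta|^{-1}\lesssim R^3M^{1/4}$ for admissible $\zeta$. Therefore
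\begin{equation}\label{small}
\bigl\||X_M-\zeta|^{-1/2}\,\Xi(\zeta)\,|X_M-\zeta|^{-1/2}\bigr\|_{\rm HS}\lesssim R^5M^{-1/4}=M^{-1/5}.
\end{equation}

\emph{Comparison of eigenvalues and projections.}
Let $\mu_a$ and $\wh\mu_a$ be the eigenvalues of $X_M$ and $X_{M^2}+\theta$. For real admissible $\zeta$, the bound~\eqref{small} shows that the Schur complement has the same inertia as $X_M-\zeta$. Inertia is additive under Schur complements, and $Z+\theta-\zeta$ has one negative eigenvalue for each of its negative labels. Hence, for $|a|\le M$, we have $\wh\mu_a<\zeta$ if and only if $\mu_a<\zeta$. For $a\in I$ we have $|\mu_a|\le2R^2$, and there are admissible points on both sides of $\mu_a$ within distance $O(R^3M^{-1/4})$. Thus
\[
|\wh\mu_a-\mu_a|\lesssim M^{-1/5},\qquad a\in I .
\]
If either value of $\Psi$ in~\eqref{step} is nonzero, then the gaps within $I$ of both matrices exceed some $\delta=\delta(\kappa)>0$. For $|a|\le m$, integrate the inverse of the Schur complement over the admissible circle $|\zeta-\mu_a|=\delta/2$. By~\eqref{small}, the upper left block of the $a$-th eigenprojection of $X_{M^2}$ differs from the $a$-th eigenprojection of $X_M$ by $O(M^{-1/5})$. Since $\kappa$ is Lipschitz and $\Psi$ is bounded, \eqref{step} follows.
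\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:var}]
By~\eqref{A}, Cauchy--Schwarz and Lemma~\ref{lem:overlap}(iv),
\begin{equation}\label{decay}
|A(c)|\lesssim\bigl(1+N(1-c^2)\bigr)^{-2}.
\end{equation}
Lemma~\ref{lem:exact} gives
\[
\E F_K^2=\frac{\nu}{|\Sigma|}\iint J(x,y)\,\frac{A(c(x,y))}{c(x,y)}\dif x\dif y .
\]
For $|c|\le1/2$ we have $|A(c)/c|\le2A(1/2)\lesssim N^{-2}$. For $c(x,y)\le-1/2$, \eqref{A} and~\eqref{GG} give $|A|\lesssim\E(\Tr\cG(x)\cG(y))^2\prec N^{-2}$. So both regions are negligible. In the remaining region, \eqref{decay} restricts the integral to a neighbourhood of the diagonal. There we substitute $y=\exp_x(\zeta/\sqrt\nu)$ with $\zeta\in\R^2$. For fixed $\zeta$ we have $\nu(1-c^2)\to|\zeta|^2$ and $J/c\to1$. By Lemma~\ref{lem:limit}, \eqref{decay} and dominated convergence,
\[
\E F_K^2\to v(\kappa):=2\pi\int_0^\infty A_\infty(\sigma)\,\sigma\dif\sigma .
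\]
The same argument in~\eqref{Q} gives $2\pi Q(K)\to v(\kappa)$.

Now let $L$ be constant and finitely supported. The function $T_L$ is bounded, and it is smooth outside an algebraic set of codimension three. By~\eqref{energy} and Lemma~\ref{lem:gap},
\[
\E|\nabla T_L|^2=\nu\,\E\,\cE(L)\lesssim\nu\,\cE_0(L).
\]
Hence $T_L$ lies in the Gaussian Sobolev space $H^1$. Cauchy--Schwarz in the Hermite expansion yields
\[
\Bigl(\E\sum_{a,b}K_{ab}L_{ab}\Bigr)^2=(\E\Tr T_KT_L)^2\le Q(K)\Bigl(\E\,\cE(L)+\frac1\nu\sum_{a,b}L_{ab}^2\Bigr).
\]
Letting $N\to\infty$ proves~\eqref{lower}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Benigni} L. Benigni, \emph{Eigenvectors distribution and quantum unique ergodicity for deformed Wigner matrices}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{56} (2020).

\bibitem{BY} P. Bourgade and H.-T. Yau, \emph{The eigenvector moment flow and local quantum unique ergodicity}, Comm. Math. Phys. \textbf{350} (2017).

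\bibitem{CEHK} G. Cipolloni, L. Erd\H{o}s, J. Henheik and O. Kolupaiev, \emph{Eigenvector decorrelation for random matrices}, arXiv:2410.10718.

\bibitem{SFF} G. Cipolloni, L. Erd\H{o}s and D. Schr\"oder, \emph{On the spectral form factor for random matrices}, Comm. Math. Phys. \textbf{401} (2023).

\bibitem{Quenched} G. Cipolloni, L. Erd\H{o}s and D. Schr\"oder, \emph{Quenched universality for deformed Wigner matrices}, Probab. Theory Related Fields \textbf{185} (2023), arXiv:2106.10200.

\bibitem{ESY} L. Erd\H{o}s, B. Schlein and H.-T. Yau, \emph{Semicircle law on short scales and delocalization of eigenvectors for Wigner random matrices}, Ann. Probab. \textbf{37} (2009).

\bibitem{EY} L. Erd\H{o}s and H.-T. Yau, \emph{Gap universality of generalized Wigner and $\beta$-ensembles}, J. Eur. Math. Soc. \textbf{17} (2015).

\bibitem{EYY} L. Erd\H{o}s, H.-T. Yau and J. Yin, \emph{Rigidity of eigenvalues of generalized Wigner matrices}, Adv. Math. \textbf{229} (2012).

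\bibitem{GW} O. Gat and M. Wilkinson, \emph{Correlations of quantum curvature and variance of Chern numbers}, SciPost Phys. \textbf{10} (2021), 149, arXiv:2012.03884.

\bibitem{HKGG} N. Hahn, M. Kieburg, O. Gat and T. Guhr, \emph{Winding number statistics for chiral random matrices: universal correlations and statistical moments in the unitary case}, J. Math. Phys. \textbf{66} (2025), 101902.

\bibitem{KV} C. Kipnis and S. R. S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. \textbf{104} (1986).

\bibitem{SWG} O. Swartzberg, M. Wilkinson and O. Gat, \emph{Universal Chern number statistics in random matrix fields}, SciPost Phys. \textbf{15} (2023), 015, arXiv:2207.14073.

\bibitem{Tao} T. Tao, \emph{The asymptotic distribution of a single eigenvalue gap of a Wigner matrix}, Probab. Theory Related Fields \textbf{157} (2013).

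\bibitem{TKNN} D. J. Thouless, M. Kohmoto, M. P. Nightingale and M. den Nijs, \emph{Quantized Hall conductance in a two-dimensional periodic potential}, Phys. Rev. Lett. \textbf{49} (1982), 405.

\bibitem{THGGK} P. Toschka, L. Haas, T. Guhr, O. Gat and M. Kieburg, \emph{Winding number statistics of a parametric chiral symplectic random matrix ensemble}, arXiv:2609.29088.

\bibitem{WW} P. N. Walker and M. Wilkinson, \emph{Universal fluctuations of Chern integers}, Phys. Rev. Lett. \textbf{74} (1995), 4055.

\end{thebibliography}

\end{document}
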